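\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,esint,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetry and needles in solid-solid phase transitions]{One-dimensional symmetry and needles in solid-solid phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B53, 35J30, 49N60, 74N15}
\keywords{Solid-solid phase transitions, entire minimizers, conjectures of De Giorgi and Gibbons, needles}

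\begin{abstract}
We study entire minimizers $u\colon\R^n\to\R^m$ of the two-gradient energy
\[
E[u]=\int W(\nabla u)+|\nabla^2u|^2\,dx
\]
with two rank-one connected wells. Under a structural condition on $W$ which makes the planar interface optimal, we show that analogues of Gibbons' conjecture and of Savin's flatness theorem hold for minimizers in every dimension. The same is true of De Giorgi's conjecture if the energy grows at most like $R^{n-\gamma}$ for some $\gamma>0$. In contrast with the Allen--Cahn equation, minimality alone does not imply symmetry in any dimension $n\ge2$: we construct an entire minimizer describing a needle of one phase inside the other. It shows that the growth rate $|x|^{1/2}$ in our flatness theorem is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Twin boundaries separate the variants of martensite in shape-memory alloys and ferroelastic crystals. They are usually flat, with a normal dictated by crystallography, but they also bend and meet in pairs at the tips of thin needles \cite{BJ,BSK}. Their inner structure is commonly described by strain-gradient theories \cite{BK}. If frame indifference is disregarded and lengths are measured in units of the interface width, the energy is
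\begin{equation}\label{energy}
E[u,\Omega]:=\int_\Omega W(\nabla u)+|\nabla^2u|^2\,dx,
\end{equation}
where $W$ vanishes at two rank-one connected matrices. Its entire minimizers are the possible local models for minimizers in large samples. They solve
\begin{equation}\label{EL}
2\Delta^2u=\Div DW(\nabla u).
\end{equation}
The aim of this paper is to decide when such a minimizer must be a planar interface, i.e., to address for \eqref{energy} the questions which De Giorgi and Gibbons raised for liquid-liquid transitions.

We first recall what is known. De Giorgi \cite{DG} conjectured that bounded monotone solutions of the Allen--Cahn equation are one-dimensional for $n\le8$. This was proved in \cite{GG,AC} for $n=2,3$, and by Savin \cite{S} for $n\le8$ under an assumption on the limits at infinity; see \cite{O} for a recent preprint without that assumption. It fails for $n\ge9$ \cite{dPKW}. Savin also showed that asymptotically flat minimizers are one-dimensional, and deduced that so are \emph{all} bounded minimizers for $n\le7$. This range is optimal \cite{LWW}. Gibbons' conjecture, where monotonicity is replaced by uniform convergence to the wells, holds in all dimensions \cite{BBG,BHM,F}. It extends to certain fourth-order equations which split into second-order ones \cite{BH}.

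For \eqref{energy}, most of the literature concerns sharp-interface limits \cite{CFL,CS,DF}, or the scaling and self-similarity of microstructures \cite{KM,C,KK}. Conti, Fonseca, and Leoni \cite{CFL} gave conditions on $W$ under which the planar interface is optimal, and showed that in general it is not. The work closest to ours is by Ignat and Monteil \cite{IM}. They formulate a De Giorgi-type problem for a nonlinear Stokes system, which in the plane is equivalent to \eqref{EL} with $m=1$. For several classes of potentials they prove symmetry of solutions which are \emph{periodic} along the interface and minimize the total energy. As they point out, no Liouville theorem or monotonicity formula was available with which to treat the whole space. To our knowledge, the problem without periodicity has remained open even for $n=2$.

Our results are the following. First, Theorem \ref{thm:flat} shows that, in every dimension, an entire minimizer is planar if it blows down to an interface of multiplicity one. The same holds if it stays on average within distance $\delta|x|^{1/2}$ of a planar map, with $\delta$ small. Second, Theorem \ref{thm:GDG} establishes Gibbons' conjecture for minimizers, and De Giorgi's conjecture for minimizers with energy growth $O(R^{n-\gamma})$, again for all $n$. Third, Theorem \ref{thm:needle} shows that Savin's classification of minimizers fails already in the plane. The counterexample is a semi-infinite needle with displacement of order $|x|^{1/2}$. Needles have been studied through reduced models and shape optimization \cite{BSK,CLLRZ}; here no ansatz is made on the geometry.

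No maximum principle is available for \eqref{EL}. We argue by decay of an excess, in the spirit of \cite{DCL} and of Wang's proof \cite{Wa} of Savin's theorem. The linearized problem is a transmission problem of linear elasticity and involves no minimal surfaces. There are two main obstacles. One is that the interface is not known to be a graph. We define its position only on vertical lines of small excess, and pass to the other lines by Kirszbraun's theorem. The other is that a cut-off across an inclusion costs the volume of the inclusion, whereas the energy controls only its area. We repair the cut-off on a stopping-time family of cells with the aspect ratio of the Kohn--Müller construction \cite{KM}. The needle is obtained by a blow-up at the tip of a long inclusion. On large scales, thin inclusions act as cracks with a sign constraint, as in \cite{CDZ}, and we use the resulting convex problem to bound the energy near the tip.

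Section \ref{sec:main} contains the assumptions and the statements. We prove a Caccioppoli inequality in Section \ref{sec:cacc} and the symmetry results in Section \ref{sec:sym}. Needles are constructed in Section \ref{sec:needle}. The gluing construction used in these sections is carried out in Section \ref{sec:glue}.

Let us fix the notation. We write $x=(x',x_n)$, call the direction $e_n$ vertical, and denote by $\nabla'$ the gradient in $x'$. We set $Q_R:=(-R,R)^n$ and $Q_R':=(-R,R)^{n-1}$. The segment $\{x'\}\times(-R,R)$ is a \emph{column} of $Q_R$, and sets of columns are identified with subsets of $Q'_R$. We write $t_\pm:=\max\{\pm t,0\}$, and $\med$ is the median of three numbers. Finally, $\varrho\in C_c^\infty(Q_1)$ is a fixed even mollifier.

\section{Setting and main results}\label{sec:main}

\subsection{Assumptions}
Let $n\ge2$ and $m\ge1$. After subtracting a linear map, rotating, and rescaling, two rank-one connected wells take the form $\pm A$ with $A:=e_1\otimes e_n$. Given $W\in C^\infty(\R^{m\times n})$, we set $w(p):=W(pA)$ and $F^\perp:=F-F_{1n}A$. We always assume:
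\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} \emph{(Nondegenerate wells)} The function $w$ is nonnegative, vanishes exactly at $\pm1$, and $w''(\pm1)>0$.
\item\label{H2} \emph{(Structure)} There is $c_*>0$ such that $W(F)\ge w(F_{1n})+c_*|F^\perp|^2$ for all $F$.
\end{enumerate}
Only for the construction of needles, we also require:
\begin{enumerate}[resume,label=(H\arabic*)]
\item\label{H3} $W(F)=|F|^2$ outside a compact set, and $W(F)\ge W(F_{11}e_1\otimes e_1+F_{1n}A)$ for all $F$.
\end{enumerate}

\begin{remark}[Comments on the assumptions]
{\rm (a)} Condition \ref{H2} is a coercive form of the one-dimensionality conditions in \cite{CFL}. Both $|F-A|^2|F+A|^2$ and the Kohn--Müller potential $(F_{1n}^2-1)^2+|F^\perp|^2$ satisfy \ref{H1}--\ref{H2}.

{\rm (b)} The inequality in \ref{H3} is void for $n=2$, $m=1$. In any dimension, \ref{H1}--\ref{H3} hold for
\[
W(F)=|F|^2+\zeta(|F^\perp|^2/K)\,\big(w(F_{1n})-F_{1n}^2\big),
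\]
where $w$ is as in \ref{H1} with $w(p)=p^2$ for large $|p|$, $\zeta\in C_c^\infty(\R)$, $\zeta(0)=1$, and $K$ is large.
\end{remark}

Let $q$ be the smooth function with $q^2=w$ which is positive in $(-1,1)$ and negative outside $[-1,1]$. We define the optimal profile $V$, its primitive $U$, and the surface tension $\sigma$ by
\[
V'=q(V),\quad V(0)=0,\qquad U(t):=\int_0^tV,\qquad \sigma:=2\int_{-1}^1q .
\]
By \ref{H1}, $|V(t)-\sgn t|+|V'(t)|+|V''(t)|\le Ce^{-c|t|}$. We set $V_h:=V(\cdot-h)$ for $h\in\R$, and $V_{\mp\infty}:=\pm1$.

\begin{definition}
A Lipschitz map $u\in H^2_{\rm loc}(\Omega;\R^m)$ is a \emph{minimizer} in $\Omega$ if $E[u,\Omega']\le E[u+\varphi,\Omega']$ for all $\Omega'\Subset\Omega$ and $\varphi\in C_c^\infty(\Omega';\R^m)$. It is \emph{entire} if $\Omega=\R^n$. A map is \emph{planar} if its gradient is $V_h(x_n)A$ or $V_h(-x_n)A$ for some $h\in[-\infty,\infty]$.
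\end{definition}

The Lipschitz bound corresponds to the boundedness assumption in the classical conjectures. By approximation, any Lipschitz $\varphi\in H^2$ with compact support is admissible. If $|\nabla u|\le L$, interior estimates for \eqref{EL} bound each derivative of $\nabla u$ in terms of $L$ at distance at least $1$ from $\partial\Omega$. Unless stated otherwise, constants depend on $n$, $m$, $W$, and $L$.

\subsection{Main results}

\begin{theorem}[Flatness]\label{thm:flat}
Assume \ref{H1}--\ref{H2}. For every $L$ there is $\delta_*>0$ such that an entire minimizer with $|\nabla u|\le L$ is planar if one of the following holds:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\limsup_{R\to\infty}R^{-n-1}\int_{Q_R}|u-P|^2\,dx<\delta_*$ for some planar map $P$;
\item along a sequence $R_k\to\infty$, we have $\nabla u(R_k\,\cdot)\to\sgn(x_n)A$ in measure on $Q_1$, and $E[u,Q_{R_k}]\le(\sigma+\delta_*)|Q'_{R_k}|$;
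\item $\liminf_{R\to\infty}R^{1-n}E[u,Q_R]<\delta_*$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Conjectures of Gibbons and De Giorgi]\label{thm:GDG}
Assume \ref{H1}--\ref{H2}. An entire minimizer is planar if one of the following holds:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\nabla u(x)\to A^\pm$ as $x_n\to\pm\infty$, uniformly in $x'$, for some $A^+,A^-\in\{A,-A\}$;
\item $\partial_n^2u^1\ge0$, and $E[u,Q_R]=O(R^{n-\gamma})$ as $R\to\infty$ for some $\gamma>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Needles]\label{thm:needle}
Assume \ref{H1}--\ref{H3}. There is an entire minimizer $u(x)=s(x_1,x_n)e_1$ whose gradient is not a function of $x\cdot\xi$ for any $\xi\in\R^n$. For $R\ge1$ it satisfies
\[
cR^{n-1}\le E[u,Q_R]\le CR^{n-1},\qquad \int_{Q_R}|u-Ax|^2\,dx\le CR^{n+1}.
\]
For every $p\in(-1,0]$, the set $\{\partial_ns<p\}\subset\R^2$ is unbounded, lies in $\{x_1<0\}$, and has area at most $CR^{3/2}$ in $(-R,R)^2$.
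\end{theorem}

In particular, the smallness of $\delta_*$ in Theorem \ref{thm:flat}(i) and (iii) cannot be dropped. For $n=2$ and $m=1$, the rotated gradients $\nabla^\perp u$ are exactly the bounded entire minimizers of the Stokes energy of \cite{IM} with the corresponding potential, so the three theorems apply to that problem as well. We do not treat non-minimizing solutions, and we do not know whether the growth condition in Theorem \ref{thm:GDG}(ii) is needed.

\section{The Caccioppoli inequality}\label{sec:cacc}

\subsection{The excess}
We write $u=(s,\bar u)$ with $s:=u^1$. Let $Z(F):=W(F)-w(F_{1n})$ and $\Phi(p):=2\int_{-1}^pq_+$. Completing the square as in \cite{MM}, we define the excess density
\begin{align*}
\mathcal D(u)&:=W(\nabla u)+|\nabla^2u|^2-\partial_n\Phi(\partial_ns)\\
&\phantom{:}=Z(\nabla u)+\big(|\nabla^2u|^2-|\partial_n^2s|^2\big)+\big(\partial_n^2s-q_+(\partial_ns)\big)^2+q_-(\partial_ns)^2\ge0,
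\end{align*}
and we set $D(R):=\int_{Q_R}\mathcal D(u)$. We have subtracted a null Lagrangian, so minimizers of $E$ also minimize $\int\mathcal D$. Moreover,
\begin{equation}\label{ED}
|E[u,Q_R]-D(R)|\le\sigma|Q_R'|.
\end{equation}
Let $\mathcal P_h$ be the set of maps with gradient $V_h(x_n)A$. Then $\mathcal D(u)\equiv0$ if and only if $u\in\mathcal P_h$ for some $h\in[-\infty,\infty]$. The other orientation is reduced to this one by $u\mapsto-u(-\,\cdot)$, which preserves minimality.

For scalar functions we use the densities
\begin{align*}
\fd(s)&:=|\nabla's|^2+|\nabla\nabla's|^2+\big(\partial_n^2s-q_+(\partial_ns)\big)^2+q_-(\partial_ns)^2,\\
\fe(s)&:=|\nabla's|^2+(|\partial_ns|-1)^2+|\nabla^2s|^2.
\end{align*}
On bounded sets, \ref{H2} gives $c_*|F^\perp|^2\le Z(F)\le C|F^\perp|^2$ and $|DZ(F)|\le C|F^\perp|$. Hence, for bounded gradients, $\mathcal D(u)$ is comparable to $\fd(s)+|\nabla\bar u|^2+|\nabla^2\bar u|^2$, and the energy density is comparable to the same expression with $\fe$ in place of $\fd$. For bounded gradients and any vertical segment $J$ we also have
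\begin{gather}
\fd(s)\le C\fe(s),\qquad \int_J\fe(s)\le C\Big(1+\int_J\fd(s)\Big),\label{de}\\
\fd(s+\varphi)\le C\big(\fd(s)+|\nabla\varphi|^2+|\nabla^2\varphi|^2\big),\quad\text{and likewise for }\fe.\label{pert}
\end{gather}

\begin{lemma}[Stability of the profile]\label{lem:1D}
There are $\delta_1,K_1>0$ with the following property. Let $I$ be a bounded interval with $|I|\ge1$, let $p\in H^1(I)$ with $|p|\le L$, and suppose that $\omega:=\int_I(p'-q_+(p))^2+q_-(p)^2\le\delta_1$. Then $\|p-V_h\|_{H^1(I)}^2\le K_1\omega$ for some $h\in[-\infty,\infty]$.
\end{lemma}

\begin{proof}
The function $g:=p'-q(p)$ satisfies $\|g\|_{L^2}^2\le2\omega$. Since $\|(|p|-1)_+\|_{H^1}^2\le C\omega$, we have $|p|\le1+C\sqrt\omega$. Let $t_0$ be a zero of $p$ if there is one, the left endpoint of $I$ if $p>0$, and the right endpoint if $p<0$. Choose $h$ such that $V_h(t_0)$ is the point of $[-1,1]$ closest to $p(t_0)$, and put $y:=p-V_h$.

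If $I$ extends to the right of $t_0$, then $V_h(t_0)\ge0$. Fix $\kappa,T>0$ such that $q'\le-c$ on $[1-2\kappa,1+2\kappa]$ and $V(T)=1-\kappa$. Gronwall's inequality gives $|y|\le C\sqrt\omega$ on $[t_0,t_0+T]\cap I$. Afterwards $(y^2)'\le-cy^2+Cg^2$ as long as $|y|\le\kappa$. For small $\delta_1$ this condition persists, and integration gives $\int_{t>t_0}y^2\le C\omega$. The left side is symmetric, and $|y'|\le C|y|+|g|$ concludes the proof.
\end{proof}

The next statement replaces the usual cut-off argument. We postpone its proof to Section \ref{sec:glue}.

\begin{proposition}[Gluing]\label{prop:glue}
For every $L$ there are $\kappa,C>0$ with the following property. Let $r>0$, $\rho\ge32$, and $S:=Q_{r+5\rho}\setminus\overline{Q_r}$. Let $s^0,s^1\in C^2(\overline S)$ with $|\nabla s^i|+|\nabla^2s^i|\le L$, and assume that $z:=s^1-s^0$ satisfies $|z|\le\kappa\rho$. For a measurable set $G\subset\R^{n-1}$ put
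\[
\nu:=\fd(s^0)+\fd(s^1)+\rho^{-2}z^2+\chi_G(x')\big(|\partial_nz|^2+|\partial_n^2z|^2\big)+\chi_{G^c}(x')\big(\fe(s^0)+\fe(s^1)\big).
\]
Then there is $\tilde s\in C^2(\overline S)$, equal to $s^0$ near $\partial Q_r$ and to $s^1$ near $\partial Q_{r+5\rho}$, such that $|\nabla\tilde s|\le C$ and $\int_S\fd(\tilde s)\le C\int_S\nu$.
\end{proposition}

\subsection{A curved comparison profile}

\begin{lemma}\label{lem:eta}
Let $s\in C^2(\overline{Q_{8R}})$ with $|\nabla s|\le L$, let $|h_0|\le R/2$, and set
\[
Y:=R^{-2}\int_{Q_{8R}}|s-U(x_n-h_0)|^2,\qquad X:=Y+\int_{Q_{8R}}\fd(s).
\]
Suppose that $R\ge1/\delta$ and $X\le\delta R^n$, with $\delta$ sufficiently small. Then there are $G\subset Q'_{2R}$ and $\eta\in C^\infty(\overline{Q_{2R}})$ with $|\nabla\eta|+|\nabla^2\eta|\le C$ such that, for $z:=s-U(x_n-\eta)$,
\begin{gather}
|Q'_{2R}\setminus G|+\int_{Q_{2R}}|\nabla\eta|^2+|\nabla^2\eta|^2+\chi_G\big(|\partial_nz|^2+|\partial_n^2z|^2\big)\le CX,\label{eta1}\\
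R^{-2}\int_{Q_{2R}}|\eta-h_0|^2+z^2\le CY+C\delta^{1/n}X.\label{eta2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1 (Position of the interface in a good column).}
Let $I:=(-8R,8R)$ and $I':=(-3R,3R)$. For $f\in H^2(I)$ put $\omega(f):=\min_{|h|\le R}\|f'-V_h\|^2_{H^1(I)}$, and let $\mathcal G:=\{\omega\le\omega_0\}$ for a small constant $\omega_0$. Fix a probability density $\varrho_1\in C_c^\infty(-1,1)$ with $\int V\varrho_1=0$, and define
\[
\Theta_f(h):=\int f'(h+t)\varrho_1(t)\,dt\qquad\text{for }|h|\le2R.
\]
Let $f\in\mathcal G$, and let $\bar h$ attain $\omega(f)$. Then $\Theta_f$ is $C\sqrt{\omega(f)}$-close in $C^1$ to $\Theta_U(\cdot-\bar h)$, which has positive derivative and vanishes at $\bar h$. Thus $\Theta_f$ has a unique zero $h_f$, with $|h_f-\bar h|\le C\sqrt{\omega(f)}$ and $|\Theta_f(h)|\ge c\min\{1,|h-h_f|\}$. The remainder $k_f:=f-U(\cdot-h_f)$ satisfies $\|k_f'\|^2_{H^1(I)}\le C\omega(f)$. In particular, $k'_f$ is small in $L^2$ and in $L^\infty$. For $t\in I'$ we set
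\[
\eta_f(t):=h_f-\tfrac12\sgn(t-h_f)\big(k_f(t)-k_f(2h_f-t)\big).
\]
Then $\eta_f(h_f)=h_f$, $|\eta_f'|\le1$, and $\|\eta_f'\|_{L^2(I')}^2\le C\omega(f)\le1$.

\emph{Step 2 (Lipschitz dependence).}
We claim that $\|\eta_f-\eta_g\|_{L^2(I')}\le C\Delta$ for $f,g\in\mathcal G$, where $\Delta:=\|f-g\|_{L^2(I)}$. Assume $d:=h_g-h_f\ge0$. From $|\Theta_f-\Theta_g|\le C\Delta$ we get $\min\{1,d\}\le C\Delta$. If $d\ge1$, then $(f-g)'\ge c$ on $[h_f,h_g]$, whence $d^3\le C\Delta^2$. In all cases $d^2+d^3\le C\Delta^2$. The function
\[
\lambda(t):=k_g(t)-k_f(t)=\int_{h_f}^{h_g}V(t-r)\,dr-(f-g)(t)
\]
therefore satisfies $\|\lambda-d\|_{L^2(t>h_g)}+\|\lambda+d\|_{L^2(t<h_f)}\le C\Delta$. For $t>h_g$ we have
\[
2(\eta_g-\eta_f)(t)=-(\lambda(t)-d)+(\lambda(2h_f-t)+d)+\big(k_g(2h_g-t)-k_g(2h_f-t)\big),
\]
and the last term has $L^2$-norm at most $2d\|k_g'\|_{L^2}$. The range $t<h_f$ is symmetric. On $[h_f,h_g]$ we have $|\eta_g-\eta_f|\le3d$. This proves the claim.

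\emph{Step 3 (Extension to all columns).}
By the Kirszbraun--Valentine theorem \cite{V}, a Lipschitz map from a subset of a Hilbert space to a Hilbert space has a global extension with the same constant. We extend $f\mapsto\eta_f$ to $L^2(I)$ and compose with the projection onto the closed convex set $\{\|\eta'\|_{L^2}\le1\}\subset L^2(I')$. Let $\eta^0(x',\cdot)$ be the image of $s(x',\cdot)$, and write $\omega(x'):=\omega(s(x',\cdot))$. We have
\begin{equation}\label{omega}
\min\{1,\omega(x')\}\le C\int_I\fd(s)\,dx_n+CR^{-3}\int_I|s-U(x_n-h_0)|^2\,dx_n.
\end{equation}
Indeed, we may assume that the first integral is small, and apply Lemma \ref{lem:1D}. If it gives $|h|\le R$, we are done. Otherwise $|\partial_ns-V_{h_0}|\ge1$ on an interval of length $R/4$, and the second integral is at least $cR^3$. Since $U(\cdot-h_0)$ is mapped to the constant $h_0$, the Lipschitz bound and \eqref{omega} yield
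\[
\int_{Q_{3R}}|\eta^0-h_0|^2\le CR^2Y,\qquad\int_{Q_{3R}}|\nabla'\eta^0|^2+|\partial_n\eta^0|^2\le CX.
\]

\emph{Step 4 (Regularization).}
Lipschitz truncation \cite[Proposition A.1]{FJM} provides $\eta^1$ with $|\nabla\eta^1|\le C$ such that $g:=\eta^1-\eta^0$ satisfies $|\{g\ne0\}|+\int_{Q_{3R}}|\nabla g|^2\le C\int_{Q_{3R}}|\nabla\eta^0|^2\le CX$. Put $\eta:=\eta^1*\varrho$. Then
\[
\int_{Q_{2R}}|\eta-\eta^1|^2+|\nabla\eta|^2+|\nabla^2\eta|^2\le CX.
\]
As $|\{g\neq0\}|\le C\delta R^n$, the inequalities of Hölder and Sobolev give $\int g^2\le C\delta^{1/n}R^2X$, and \eqref{eta2} follows.

On each column, $\min\{1,\sup|g|\}\le|\{g\ne0\}|+\int|\partial_ng|^2$ and $\sup|\eta-\eta^1|\le C\|\eta-\eta^1\|_{H^1}$. Hence $d(x'):=\sup_{|t|<2R}|\eta-\eta^0|(x',t)$ satisfies $\int_{Q'_{2R}}\min\{1,d^2\}\le CX$. Let $G:=\{\omega\le\omega_0,\ d\le1\}$, so that $|Q'_{2R}\setminus G|\le CX$. For $x'\in G$ and $h:=h_{s(x',\cdot)}$,
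\[
|\eta(x',t)-h|\le d+C\sqrt{\omega\,|t-h|}\le1+\sqrt{|t-h|}.
\]
Thus $|V^{(j)}(t-\eta)-V^{(j)}(t-h)|\le Ce^{-c|t-h|}(d+\sqrt\omega)$ for $j=0,1$, and
\[
\int_{-2R}^{2R}|\partial_nz|^2+|\partial_n^2z|^2\,dt\le C\Big(d^2+\omega+\int_{-2R}^{2R}|\partial_n\eta|^2+|\partial_n^2\eta|^2\,dt\Big).
\]
Integrating over $G$ and using \eqref{omega}, we obtain \eqref{eta1}.
\end{proof}

\begin{proposition}[Caccioppoli inequality]\label{prop:cacc}
For every $\eps\in(0,1)$ there are $\delta,C_\eps>0$ with the following property. Let $R\ge1/\delta$, and let $u$ be a minimizer in $Q_{9R}$ with $|\nabla u|\le L$. Let $P\in\mathcal P_{h_0}$, where $|h_0|\le R/2$ or $h_0=\pm\infty$, and set $Y:=R^{-2}\int_{Q_{8R}}|u-P|^2$. If $D(8R)+Y\le\delta R^n$, then
\[
D(R)\le\eps D(8R)+C_\eps Y+R^{-2}.
\]
\end{proposition}

\begin{proof}
Put $X:=D(8R)+Y+R^{-3}$. Subtracting a constant, we may assume that $P=U(x_n-h_0)e_1$ or $P=\pm x_ne_1$. In the first case we take $\eta$ and $G$ from Lemma \ref{lem:eta}, and set $s^0:=U(x_n-\eta)$.

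If $P=x_ne_1$, we set $s^0:=x_n$ and $z:=s-s^0$. Consider the columns of $Q_{8R}$ on which $\int\fd(s)$ is below a small constant, and let $h$ be given by Lemma \ref{lem:1D}. Let $G$ consist of those with $h\le-4R$. There $\|V_h-1\|_{H^1(-2R,2R)}\le Ce^{-cR}$. On those with $h>-4R$ we have $\partial_nz\le-1$ in $(-8R,-5R)$, so that $\int z^2\,dx_n\ge cR^3$. Hence \eqref{eta1}--\eqref{eta2} hold with the terms in $\eta$ omitted, as they are to be omitted below. The case $P=-x_ne_1$ is symmetric.

By \eqref{de}, \eqref{eta1}, and the inequality $\fd(U(x_n-\eta))\le C(|\nabla\eta|^2+|\nabla^2\eta|^2)$, valid whenever $|\nabla\eta|\le C$, the density
\[
\nu_0:=\mathcal D(u)+\fd(s^0)+|\nabla\eta|^2+|\nabla^2\eta|^2+\chi_G\big(|\partial_nz|^2+|\partial_n^2z|^2\big)+\chi_{G^c}\big(\fe(s^0)+\fe(s)\big)
\]
satisfies $\int_{Q_{2R}}\nu_0\le CX$. Given $N\in\mathbb N$, let $\rho:=R/(6N)$, and choose $r\in[R,2R-6\rho]$ such that $\int_{Q_{r+6\rho}\setminus Q_r}\nu_0\le CX/N$. The functions $z$, $\eta-h_0$, and $\bar u$ are $C$-Lipschitz, with squared $L^2$-norm at most $C\delta R^{n+2}$. They are thus bounded on $Q_{2R}$ by $C\delta^{1/(n+2)}R$, which is at most $\kappa\rho$ if $\delta$ is small in terms of $N$.

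Let $\zeta$ vanish on $Q_r$ and equal $1$ outside $Q_{r+\rho}$, with $|\nabla^j\zeta|\le C\rho^{-j}$. In $Q_{r+\rho}$ we define a competitor by
\[
\big(U(x_n-h_0-\zeta(\eta-h_0)),\ \zeta\bar u\big),
\]
or by $(s^0,\zeta\bar u)$ in the affine case. In $Q_{r+6\rho}\setminus Q_{r+\rho}$ we take $(\tilde s,\bar u)$, where $\tilde s$ joins $s^0$ to $s$ as in Proposition \ref{prop:glue}. The competitor has no excess in $Q_r$. Minimality and \eqref{eta2} give
\[
D(R)\le CX/N+CN^2\big(Y+\delta^{1/n}X\big).
\]
We conclude by choosing first $N$ large and then $\delta$ small.
\end{proof}

\section{Excess decay and one-dimensional symmetry}\label{sec:sym}

\subsection{Decay of the excess}
We call a column $J$ of $Q_R$ \emph{$K$-regular} if $\int_J|\partial_ns-V_h|^2\le K\int_J\fd(s)$ for some $h\in[-\infty,\infty]$. We begin with a compactness criterion.

\begin{lemma}\label{lem:comp}
Let $v_k\in C^1(\overline{Q_r})$ be such that $v_k$ and $\nabla'v_k$ are bounded in $L^2(Q_r)$. Suppose that $\int_{G_k}\|\partial_nv_k(x',\cdot)\|_{L^1}^2\,dx'\le C$ for sets with $|Q_r'\setminus G_k|\to0$. Then $\{v_k\}$ is precompact in $L^2(Q_r)$.
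\end{lemma}

\begin{proof}
The functions $x'\mapsto\|v_k(x',\cdot)\|_{L^2}$ are bounded in $H^1(Q'_r)$, so their squares are equi-integrable. Extend $v_k$ by zero. Treating $G_k$ and its complement separately, we find $\|v_k(\cdot+te_n)-v_k\|_{L^2}^2\le C|t|+o(1)$ as $k\to\infty$. Horizontal translations are controlled by $\nabla'v_k$ and by equi-integrability. The Kolmogorov--Riesz theorem applies.
\end{proof}

\begin{proposition}[Excess decay]\label{prop:decay}
For all $\gamma\in(0,1)$ and $K,L>0$ there is $\delta\in(0,1/2)$ with the following property. Let $R\ge1/\delta$, and let $u$ be a minimizer in $Q_R$ with $|\nabla u|\le L$ and $R^{-1}\le D(R)\le\delta R^n$. Suppose that the columns of $Q_R$ which are not $K$-regular have measure at most $\delta R^{n-1}$. Then $D(\theta R)\le\theta^{n-\gamma}D(R)$ for some $\theta\in[\delta,1/2]$.
\end{proposition}

\begin{proof}
Suppose that $u_k$ and $R_k$ violate the statement for $\delta=1/k$. We write $D_k(\cdot)$ for the excess of $u_k$, and set $D_k:=D_k(R_k)$ and $\Lambda_k^2:=R_k^{2-n}D_k$. Then $\lambda_k:=\Lambda_k/R_k$ satisfies
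\[
R_k^{-(n+1)/2}\le\lambda_k\to0,\qquad\int_{Q_1}\lambda_k^{-2}\,\mathcal D(u_k)(R_kx)\,dx=1.
\]
In this proof, constants may depend on the sequence.

\emph{Step 1 (Compactness).}
By Poincaré's inequality in $x'$ and Chebyshev's inequality, there is a regular column $y'$ which carries excess at most $CR_k^{1-n}D_k$ and satisfies $\int_{Q_{R_k}}|u_k(x)-u_k(y',x_n)|^2\le CR_k^2D_k$. Integrating along this column, we find $P_k\in\mathcal P_{h_k}$ with $\int_{Q_{R_k}}|u_k-P_k|^2\le CR_k^2D_k$. Define
\[
v_k(x):=\Lambda_k^{-1}(u_k-P_k)(R_kx),\qquad b_k(x'):=\int_{-1}^1|v_k|^2+\lambda_k^{-2}\,\mathcal D(u_k)(R_kx)\,dx_n.
\]
Then $b_k$ is bounded in $L^1(Q_1')$, while $v_k$, $\nabla'v_k$, and $\nabla\bar v_k$ are bounded in $L^2(Q_1)$. We may assume that $h_k/R_k\to h_\infty\in[-\infty,\infty]$.

On a rescaled regular column, with its parameter $h$, we have $\partial_nv_k=g'e_1+r$, where
\[
g'(t)=\lambda_k^{-1}(V_h-V_{h_k})(R_kt),\qquad\|r\|_{L^2(-1,1)}^2\le Cb_k(x').
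\]
The primitive $g$ is monotone and can be chosen with $\|g\|^2_{L^2(-1,1)}\le Cb_k(x')$. Its variation on $(-1/2,1/2)$ is therefore at most $C\sqrt{b_k(x')}$. By Lemma \ref{lem:comp}, a subsequence satisfies $v_k\to v$ in $L^2(Q_{1/2})$.

Let $G_k$ be the set of rescaled regular columns with $b_k\le\lambda_k^{-1}$, so that $|Q_1'\setminus G_k|\to0$. On $G_k$ we have $\|\lambda_kg\|_{L^2}\to0$ uniformly. Up to a constant and an error $O(1/R_k)$, we have $\lambda_kg(t)=|t-a|-|t-a_k|$, where $a$ and $a_k$ are the projections of $h/R_k$ and $h_k/R_k$ onto $[-1,1]$. Hence $a-a_k\to0$ uniformly on $G_k$.

Put $\varsigma(x):=\sgn(x_n-h_\infty)$. On compact subsets of $Q_{1/2}\setminus\{x_n=h_\infty\}$, both profiles are thus exponentially close to $\varsigma$. It follows that
\begin{equation}\label{Gamma}
\Gamma_k:=\chi_{G_k}\lambda_k^{-1}\big(\nabla u_k(R_k\,\cdot)-\varsigma A\big)\rightharpoonup\nabla v\quad\text{in }L^2_{\rm loc}(Q_{1/2}\setminus\{x_n=h_\infty\}).
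\end{equation}
Here we used that $\chi_{G_k}$ commutes with $\partial_n$. The bounds are asymptotically independent of the compact set. Therefore $v\in H^1(Q_{1/2}\setminus\{x_n=h_\infty\})$, and moreover $\bar v\in H^1(Q_{1/2})$. We also see that $\nabla u_k(R_k\,\cdot)\to\varsigma A$ in measure.

\emph{Step 2 (The limit equations).}
Dropping the index $k$ for a moment, let
\[
\mathcal D^*:=W(\nabla u)+|\nabla^2u|^2-2q(\partial_ns)\partial_n^2s.
\]
The derivatives of this expression with respect to $\nabla u$ and $\nabla^2u$ are
\begin{align*}
T&=DW(\nabla u)-2\partial_n\big(q(\partial_ns)\big)A=DZ(\nabla u)-2q'(\partial_ns)\big(\partial_n^2s-q(\partial_ns)\big)A,\\
\mathcal B&=2\nabla^2u-2q(\partial_ns)\,e_1\otimes e_n\otimes e_n.
\end{align*}
They satisfy $|\mathcal D^*|+|T|^2+|\mathcal B|^2\le C\mathcal D(u)$, and \eqref{EL} reads $\int T:\nabla\varphi+\mathcal B\cdot\nabla^2\varphi=0$.

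The fields $T_k:=\lambda_k^{-1}T(R_k\,\cdot)$ are bounded in $L^2$, so $(1-\chi_{G_k})T_k\to0$ in $L^1$. By Taylor expansion,
\[
\chi_{G_k}T_k=D^2W(\varsigma A)\Gamma_k+O(\lambda_k|\Gamma_k|^2)+R_k^{-1}\partial_n\big(O(|\Gamma_k|)\big).
\]
Thus \eqref{Gamma} gives $T_k\rightharpoonup T_\infty:=D^2W(\varsigma A)\nabla v$ in $L^2(Q_{1/2})$. Testing with $\varphi=\psi(\cdot/R)$ for $\psi\in C_c^\infty(Q_{1/2};\R^m)$, we obtain $\int T_\infty:\nabla\psi=0$.

Next we test with $\varphi=\zeta(\cdot/R)\partial_nu$ for $\zeta\in C_c^\infty(Q_{1/2})$. Since $T:\nabla\partial_nu+\mathcal B\cdot\nabla^2\partial_nu=\partial_n\mathcal D^*$, an integration by parts gives
\[
\Big|\int T:\partial_nu\otimes(\nabla\zeta)(\cdot/R)\Big|\le C\int_{Q_R}|\mathcal D^*|+|\mathcal B||\nabla^2u|+R^{-1}|\mathcal B|\le CD_k+C\sqrt{D_kR_k^{n-1}},
\]
where we used \eqref{ED}. Dividing by $\lambda_kR_k^n=\sqrt{D_kR_k^n}$, we find $\int T_\infty:\varsigma e_1\otimes\nabla\zeta=0$.

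\emph{Step 3 (Regularity of the limit).}
Suppose that $h_\infty=0$. Let $\mathcal H$ be the space of maps in $H^1(Q_{1/2}\setminus\{x_n=0\};\R^m)$ of which only the first component may jump. By Step 2 and density, $v\in\mathcal H$ satisfies
\[
\int D^2W(\varsigma A)\nabla v:\nabla\psi=0
\]
for all $\psi\in\mathcal H$ vanishing near $\partial Q_{1/2}$. The forms $D^2W(\pm A)$ are positive definite, and the problem is invariant under horizontal translations. By difference quotients, all horizontal derivatives of $v$ belong locally to $\mathcal H$. The equation then shows that $v$ is smooth up to $\{x_n=0\}$ from both sides. Near the origin we thus have $|v(x)-b-a\varsigma e_1|\le C|x|$ for some $b\in\R^m$ and $a\in\R$. We set $P_k':=P_k(\cdot+a\Lambda_ke_n)+\Lambda_kb$, whose interface has height $o(R_k)$.

If $h_\infty\ne0$, then $v$ is smooth near the origin. On a small multiple of $Q_{R_k}$, the map $P_k+\Lambda_kv(0)$ is exponentially close to an affine planar map, which we call $P_k'$. In both cases, for all small $\theta$,
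\[
\limsup_{k\to\infty}\,D_k^{-1}(\theta R_k)^{-2}\int_{Q_{8\theta R_k}}|u_k-P_k'|^2\le C\theta^n.
\]

\emph{Step 4 (Conclusion).}
Let $f(\theta):=\limsup_kD_k(\theta R_k)/D_k\le1$. As $R_k^{-1}\le D_k=o(R_k^n)$, Proposition \ref{prop:cacc} gives $f(\theta)\le8^{-n-1}f(8\theta)+C\theta^n$ for all small $\theta$. By iteration, $f(\theta)\le C\theta^n$. This is smaller than $\theta^{n-\gamma}$ for small $\theta$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:liou}
There is $\delta_2>0$ such that an entire minimizer with $|\nabla u|\le L$ is planar in each of the following cases:
\begin{enumerate}[label={\rm(\alph*)}]
\item $\liminf_{R\to\infty}R^{1-n}D(R)<\delta_2$;
\item $E[u,Q_R]=O(R^{n-2\gamma})$ for some $\gamma\in(0,1/2]$, and there is $C$ such that every vertical segment $J$ satisfies
\begin{equation}\label{single}
\inf_h\int_J|\partial_ns-V_h|^2\le C\Big(1+\int_Jw(\partial_ns)\Big).
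\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a), take $\gamma=1/2$ and $K=K_1$. By Lemma \ref{lem:1D}, the irregular columns of $Q_R$ have measure at most $CD(R)$. In case (b), Lemma \ref{lem:1D}, \eqref{de}, and \eqref{single} show that all columns of all cubes $Q_R$ with $R\ge1$ are $K$-regular for one constant $K$. Let $\delta$ be given by Proposition \ref{prop:decay}, and in case (a) let $\delta_2$ be a small multiple of $\delta$.

Fix $r\ge1/\delta$, and start from a large $R$ with $D(R)\le\delta_2R^{n-1}$ in case (a), or $D(R)\le\delta R^n$ in case (b). These inequalities are preserved by the decay step. We may therefore iterate until we reach a radius $R'\ge r$ with $R'<r/\delta$ or $D(R')<1/R'$. This gives
\[
D(r)\le\max\Big\{\frac1r,\ \Big(\frac r{\delta R}\Big)^{n-\gamma}D(R)\Big\}.
\]
Letting $R\to\infty$ and then $r\to\infty$, we obtain $\mathcal D(u)\equiv0$.
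\end{proof}

\subsection{Proof of the symmetry results}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We verify condition (a) of Corollary \ref{cor:liou}. In case (iii) it follows from $D(R)\le CE[u,Q_R]$. In case (ii), let $\zeta\in C_c^\infty((-1,1);[0,1])$ equal $1$ on $[-1/2,1/2]$. Since $\Phi(-1)=0$ and $\Phi(1)=\sigma$,
\[
D(R_k/2)\le E[u,Q_{R_k}]+R_k^{-1}\int_{Q_{R_k}}\zeta'(x_n/R_k)\,\Phi(\partial_ns)\le(\delta_*+o(1))|Q'_{R_k}|.
\]
In case (i) we may assume $P\in\mathcal P_h$. The Lipschitz bound gives $|u-P|\le C\rho$ on $Q_R$, with $\rho:=R^{(n+1)/(n+2)}$ and $R$ large. A linear interpolation between $u$ and $P$ in a layer of width $\rho$ shows that $D(R)\le C\rho R^{n-1}=o(R^n)$. Proposition \ref{prop:cacc} with $\eps=8^{-n}$ now applies for all large $R$. For $f(R):=R^{1-n}D(R)$ it yields
\[
f(R)\le\tfrac18f(8R)+C\delta_*+R^{-1}.
\]
Since $f(R)=o(R)$, iteration gives $f(R)\le C\delta_*+2/R$.
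\end{proof}

For Gibbons' conjecture it remains to bound the energy. This is done by Campanato's perturbation method; see \cite[Chapter III]{Gi}.

\begin{lemma}\label{lem:gibbons}
Under assumption {\rm(i)} of Theorem \ref{thm:GDG}, we have $E[u,Q_R]=O(R^{n-1})$.
\end{lemma}

\begin{proof}
Constants may depend on $u$. Fix a small $\eps>0$. Cutting off the Taylor remainder, we find smooth functions $W^\pm$ which agree with $W$ near $A^\pm$ and satisfy $|D^2W^\pm-D^2W(A^\pm)|\le\eps$ everywhere. Put $\mathcal A(x,F):=DW^\pm(F)$ for $\pm x_n>0$. Outside a horizontal slab, $\mathcal A(x,\nabla u)=DW(\nabla u)$ and $D^2W(\nabla u)\ge c$.

Differentiate \eqref{EL} in $x_j$ and test with $\zeta\partial_ju$, where $\zeta$ cuts off the slab and the complement of $Q_R$ in layers of unit width. All derivatives of $u$ being bounded, we get $\int_{Q_R}|\nabla^2u|^2+|\nabla^3u|^2\le CR^{n-1}$ for $R\ge1$. Hence
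\[
\Div\mathcal A(x,\nabla u)=\Div f,\qquad f:=\mathcal A(x,\nabla u)-DW(\nabla u)+2\nabla\Delta u,\qquad\int_{Q_R}|f|^2\le CR^{n-1}.
\]
Let $y\in u+H_0^1(Q_R)$ solve $\Div\mathcal A(x,\nabla y)=0$. By uniform convexity, $\int_{Q_R}|\nabla(u-y)|^2\le CR^{n-1}$.

The horizontal derivatives of $y$ solve a linear system with coefficients $\eps$-close to $D^2W(A^\pm)$. For the piecewise constant coefficients themselves, solutions are locally Lipschitz, as in Step 3 above. For small $\eps$, perturbation and Caccioppoli's inequality therefore give
\[
\int_{Q_r}|\nabla\nabla'y|^2\le C(r/R)^{n-1}R^{-2}\inf_{c}\int_{Q_R}|\nabla'y-c|^2\qquad\text{for }r\le R/2.
\]
By the equation, $\Xi(y):=(\nabla'y,\mathcal A(x,\nabla y)e_n)$ satisfies $|\nabla\Xi(y)|\le C|\nabla\nabla'y|$. Let $\Xi_r$ be the mean of $\Xi(u)$ on $Q_r$, and let $\omega(r):=\fint_{Q_r}|\Xi(u)-\Xi_r|^2$. Poincaré's inequality yields
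\[
\omega(\theta R)\le C\theta\,\omega(R)+C\theta^{-n}R^{-1}\qquad\text{for }\theta\le1/2.
\]
Fix $\theta$ with $C\theta\le1/2$. As $\omega$ is bounded, iteration from infinity gives $\omega(r)\le C/r$ for $r\ge1$. Thus $|\Xi_r-\Xi_{2r}|\le Cr^{-1/2}$. By assumption $\Xi_r\to0$ as $r\to\infty$, so $|\Xi_r|\le Cr^{-1/2}$. Finally, uniform convexity gives $|\nabla u-A^\pm|\le C|\Xi(u)|$ in $\{\pm x_n>0\}$, and hence $\int_{Q_r}W(\nabla u)\le Cr^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GDG}]
We apply Corollary \ref{cor:liou}(b). In case (ii), \eqref{single} holds with $h$ a point where the monotone function $\partial_ns$ changes sign, or with $h=\pm\infty$ if there is none. In case (i), we may assume by reflection that $(A^-,A^+)\ne(A,-A)$. Then \eqref{single} holds with a fixed $h\in\{0,\pm\infty\}$, and Lemma \ref{lem:gibbons} provides the growth bound.
\end{proof}

\section{Construction of needles}\label{sec:needle}

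In this section we assume \ref{H1}--\ref{H3}. By \ref{H3} and Fubini's theorem, $s(x_1,x_n)e_1$ is an entire minimizer whenever $s$ is one for the restriction of $W$ to the entries $F_{11},F_{1n}$. We may thus suppose that $n=2$ and $m=1$, so that $A=e_2$. By \ref{H2}, there are $\alpha,\beta>0$ with $W(A+F)=\alpha F_1^2+\beta F_2^2+O(|F|^3)$.

\subsection{Estimates near a tip}
We start with a gradient bound in the manner of Chipot and Evans \cite{CE}.

\begin{lemma}\label{lem:lip}
For every $L_1$ there is $L$ such that, if $R\ge1$ and $u\in H^2(B_R)$ solves \eqref{EL} with $\fint_{B_R}|\nabla u|^2\le L_1$, then $|\nabla u(0)|\le L$.
\end{lemma}

\begin{proof}
We have $\Delta^2u-\Delta u=\Div N(\nabla u)$, where $N(F):=\frac12DW(F)-F$ has compact support. Let $F_r$ be the mean of $\nabla u$ on $B_r$, and let $\omega(r)^2:=\fint_{B_r}|\nabla u-F_r|^2$. For $1\le r\le R$, let $y\in u+H_0^2(B_r)$ solve $\Delta^2y=\Delta y$. Then $\|\nabla(u-y)\|_{L^2}\le\|N(\nabla u)\|_{L^2}$.

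On scales $r\ge1$, solutions of this equation satisfy the same Caccioppoli inequality as harmonic functions. Applying it to the derivatives of $y$ and using Sobolev's embedding, we get $\sup_{B_{r/2}}|\nabla^2y|^2\le Cr^{-2}\fint_{B_r}|\nabla y-F_r|^2$. For a fixed small $\theta$ it follows that
\[
\omega(\theta r)\le\tfrac14\omega(r)+C\Big(\fint_{B_r}|N(\nabla u)|^2\Big)^{1/2},\qquad|F_{\theta r}-F_r|\le C\omega(r).
\]
Hence $\omega$ stays bounded along the radii $\theta^jR$. If $|F_r|$ exceeds a large constant, Chebyshev's inequality bounds the term in $N$ by $C\omega(r)/|F_r|\le\omega(r)/4$. Then $\omega$ is halved, so $F_r$ moves by a bounded amount during any run of such radii. Thus $|F_r|+\omega(r)\le C$ down to a radius in $[\theta,1)$, and interior estimates conclude the proof.
\end{proof}

Suppose that $|\nabla u|\le L$ in $Q_R$ and $\partial_2u\ge0$ in $Q_R\cap\{x_1>0\}$. Then $W(\nabla u)$ controls $|\partial_1u|^2+(\partial_2u-1)_+^2$ in $Q_R$, and $|\partial_2u-1|^2$ in its right half. Consequently,
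\begin{equation}\label{poinc}
\inf_c\int_{Q_R}|u-x_2-c|^2\le CR^2E[u,Q_R].
\end{equation}

\begin{proposition}[Energy decay at a tip]\label{prop:tip}
For every $L$ there is $\delta\in(0,1/2)$ with the following property. Let $u$ be a minimizer in $Q_R$ with $|\nabla u|\le L$, and let $\partial_2u\ge0$ for $x_1>0$. If $R/\delta\le E[u,Q_R]\le\delta R^2$, then $E[u,Q_{\theta R}]\le\theta E[u,Q_R]$ for some $\theta\in[\delta,1/2]$.
\end{proposition}

\begin{proof}
Let $u_k$ and $R_k$ be counterexamples for $\delta=1/k$. Then $\Lambda_k^2:=E[u_k,Q_{R_k}]$ satisfies $R_k\ll\Lambda_k^2\ll R_k^2$.

\emph{Step 1 (Compactness and lower bound).}
With $c_k$ from \eqref{poinc}, put $v_k(x):=\Lambda_k^{-1}(u_k(R_kx)-R_kx_2-c_k)$. The functions $v_k$, $\partial_1v_k$, and $(\partial_2v_k)_+$ are bounded in $L^2(Q_1)$, and $\partial_2v_k$ is bounded in $L^2(Q_1\cap\{x_1>0\})$. For a cut-off $\zeta\ge0$ and any Lipschitz function $f$, on each column we have
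\begin{equation}\label{onesided}
\int\zeta|\partial_2f|\,dx_2=\int2\zeta(\partial_2f)_++f\partial_2\zeta\,dx_2.
\end{equation}
Lemma \ref{lem:comp} thus gives $v_k\to v$ in $L^2_{\rm loc}(Q_1)$ along a subsequence. Moreover, $\nabla v_k$ is bounded in $L^1_{\rm loc}$, so $\nabla u_k(R_k\,\cdot)\to A$ in measure.

Let $\mathcal X$ be the set of $f\in L^2(Q_1)$ such that $\partial_1f\in L^2$ and $\partial_2f$ is a Radon measure whose positive part $\tau_f$ is in $L^2$. On $\mathcal X$ we consider the convex functional $\mathcal F[f,\Omega]:=\int_\Omega\alpha|\partial_1f|^2+\beta\tau_f^2$.

We expand $W$ on the set where $|\nabla u_k(R_k\,\cdot)-A|\le\eps_k$, with $\eps_k\to0$ so slowly that the complement has vanishing measure. Restriction to this set does not affect weak $L^2$-limits, and any weak limit of $(\partial_2v_k)_+$ dominates $\tau_v$. Therefore
\begin{equation}\label{lower}
\mathcal F[v,Q_{1/2}]+\beta\int_{Q_{1/2}\cap\{x_1>0\}}(\partial_2v)_-^2\le\liminf_{k\to\infty}\Lambda_k^{-2}E[u_k,Q_{R_k/2}].
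\end{equation}

\emph{Step 2 (Recovery sequences).}
Let $f\in\mathcal X$ and $r\in(1/2,3/4)$. We construct $y_k$, with uniformly bounded first and second derivatives, such that
\begin{equation}\label{rec}
\frac{y_k(R_kx)-R_kx_2-c_k}{\Lambda_k}\to f\ \text{ in }L^2(Q_r),\qquad\limsup_{k\to\infty}\frac{E[y_k,Q_{rR_k}]}{\Lambda_k^{2}}\le\mathcal F[f,Q_r].
\end{equation}
By mollification and a diagonal argument, we may take $f$ smooth. Fix a smooth function $\mu>0$ and $M\in\mathbb N$. For $j\in\mathbb Z$ let
\[
f^j(x):=f(x)+\mu(x)(x_2-j/M),\qquad y^j(x):=x_2+c_k+\Lambda_kf^j(x/R_k),\qquad t_j:=jR_k/M.
\]
In the strip $\{t_j\le x_2\le t_{j+1}\}$ define
\[
y(x):=\max\big\{y^j(x),\ y^{j-1}(x_1,t_j)-(x_2-t_j)\big\}.
\]
For large $k$, the function $y$ is continuous and $|\nabla y|\le2$. The second term is selected in a layer of thickness $O(\Lambda_k)$, bounded by Lipschitz graphs, in which $\nabla y=-A+O(\Lambda_k/R_k)$.

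Let $y_k:=y*\varrho$. The layers contribute $O(\Lambda_k^3/R_k)$ to its energy, and the unit neighborhoods of the graphs contribute $O(R_k)$. Both are $o(\Lambda_k^2)$. In the rest of the $j$-th strip, the energy divided by $\Lambda_k^2$ converges to the integral of $\alpha|\partial_1f^j|^2+\beta|\partial_2f^j|^2$ over the rescaled strip. Letting $M\to\infty$ and then $\mu\to(\partial_2f)_-$ uniformly, we obtain \eqref{rec} by diagonalization.

\emph{Step 3 (Minimality of the limit).}
Suppose that $f=v$ outside $Q_{1/2}$. Then $z:=u_k-y_k$ satisfies $\sup|z|=o(R_k)$ and $\int z^2=o(R_k^2\Lambda_k^2)$ on $Q_{rR_k}\setminus Q_{R_k/2}$. Divide this region into $N$ shells of equal width. In the shell of least total energy we apply Proposition \ref{prop:glue} with $G=\emptyset$. By minimality and \eqref{de},
\[
E[u_k,Q_{R_k/2}]\le E[y_k,Q_{rR_k}]+(C/N+o(1))\Lambda_k^2+CR_k.
\]
We let $k\to\infty$, $N\to\infty$, and $r\to1/2$. This bounds the left-hand side of \eqref{lower} by $\mathcal F[f,Q_{1/2}]$. Hence $v$ minimizes $\mathcal F$ among such $f$. The choice $f=v$ shows that $\partial_2v\ge0$ in $Q_{1/2}\cap\{x_1>0\}$.

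\emph{Step 4 (The stress is a subsolution).}
We claim that $\tau:=\tau_v$ satisfies
\begin{equation}\label{sub}
\alpha\partial_1^2v+\beta\partial_2\tau=0,\qquad\alpha\partial_1^2\tau+\beta\partial_2^2\tau\ge0\qquad\text{in }Q_{1/2}.
\end{equation}
Let $f_j$ be mollifications of $v$, and choose $\eps_j\downarrow0$ with $\eps_j\int_{Q_{1/2}}|\nabla f_j|^2\to0$. Let $g_j$ minimize $\mathcal F[g,Q_{1/2}]+\eps_j\int(\partial_2g)_-^2$ in $f_j+H_0^1(Q_{1/2})$, and extend it by $f_j$. By Poincaré's inequality in $x_1$, a subsequence converges weakly in $L^2_{\rm loc}$ to some $g\in\mathcal X$ with $g=v$ outside $Q_{1/2}$. Moreover, $(\partial_2g_j)_+\rightharpoonup\tau^*\ge\tau_g$, and
\[
\int_{Q_{1/2}}\alpha|\partial_1g|^2+\beta(\tau^*)^2\le\mathcal F[v,Q_{1/2}]\le\mathcal F[g,Q_{1/2}].
\]
Thus $\tau^*=\tau_g$ in $Q_{1/2}$ and $g$ is a minimizer. Strict convexity in $\partial_1g$ gives $g=v$.

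The regularized problem is uniformly convex, so $p:=\partial_2g_j\in H^1_{\rm loc}$, and
\[
\alpha\partial_1^2g_j+\partial_2(\beta p_+-\eps_jp_-)=0.
\]
Differentiate in $x_2$, test with $\zeta\min\{p_+/t,1\}$ for $\zeta\ge0$, and let $t\downarrow0$. This gives $\alpha\partial_1^2p_++\beta\partial_2^2p_+\ge0$. As $\eps_jp_-\to0$ in $L^2$, we obtain \eqref{sub} in the limit.

\emph{Step 5 (Conclusion).}
By \eqref{sub}, $\tau$ is locally bounded, and the measure $\mu:=\tau-\partial_2v\ge0$ satisfies $\partial_1^2\mu\ge0$. For a fixed cut-off $\zeta(x_2)\ge0$, the marginal $x_1\mapsto\int\zeta\mu\,dx_2$ is therefore a convex function. It vanishes for $x_1>0$ by Step 3, so it is $O(|x_1|)$. For small $\theta$ and a.e.\ $|x_1|<\theta$, the variation of $v(x_1,\cdot)$ on $(-\theta,\theta)$ is consequently at most $C\theta$.

For $x_1>0$ we have $\alpha\partial_1^2v+\beta\partial_2^2v=0$ with $\partial_2v=\tau$ bounded. Near the origin this gives $|\nabla^2v|\le C/x_1$, and hence $|\partial_1v|\le C|\log x_1|$. The average $\tilde v(x_1):=\int v(x_1,\theta t)\varrho_1(t)\,dt$ thus satisfies $|\tilde v'(\theta)|\le C|\log\theta|$, and $|\tilde v''|\le C/\theta$ by \eqref{sub}. Altogether, the essential oscillation of $v$ on $Q_\theta$ is at most $C\theta|\log\theta|$.

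Let $a(\theta):=\limsup_k\Lambda_k^{-2}E[u_k,Q_{\theta R_k}]\le1$. By \eqref{ED}, the energy may be replaced by the excess in this definition. Proposition \ref{prop:cacc} with an affine $P$ gives $a(\theta)\le8^{-2}a(8\theta)+C\theta^{3/2}$ for all small $\theta$. Hence $a(\theta)\le C\theta^{3/2}<\theta$ for small $\theta$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:needle}}

\begin{proof}
\emph{Step 1 (A long inclusion).}
Let $H$ be large, and let $\zeta\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$. Set $b(x_1):=H\zeta(x_1/H^2)$ and
\[
u^0:=\big(x_2-2\zeta(x_2/H^2)\med(x_2,-b(x_1),b(x_1))\big)*\varrho.
\]
Before mollification, the gradient is within $C/H$ of the wells, equals $A$ outside $Q_{2H^2}$, and jumps along curves of length $O(H^2)$. Hence $E[u^0,\R^2]\le CH^2$. By the direct method, $E[\cdot,\R^2]$ attains its minimum among the $H^2_{\rm loc}$-functions equal to $u^0$ in $\{x_1<0\}$. Let $u_H$ be such a minimizer. Lemma \ref{lem:lip} on balls of radius $H$ shows that $|\nabla u_H|\le L$ in $\{x_1\ge H\}$, with $L$ independent of $H$.

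In $\{x_1\ge2H\}$, the gradient is Lipschitz and the energy is finite, so $\nabla u_H$ tends to a single well at infinity. This well is $A$, because $\partial_1u_H\in L^2$ implies $u_H(2H,\cdot)-u^0(0,\cdot)\in L^2(\R)$. The set $\{x_1\ge2H,\ \partial_2u_H\le0\}$ is therefore compact. Let $d$ be the largest value of $x_1$ on it, with $d:=2H$ if it is empty.

For $d<t<H^2/2$, the function $u_H-x_2$ takes the values $\mp2H$ at $(0,\pm t)$. Along $\Gamma_t:=\partial Q_t\cap\{x_1>0\}$, the square of its tangential derivative is at most $CW(\nabla u_H)$. On the vertical side this holds because $\partial_2u_H>0$. Thus $H^2\le Ct\int_{\Gamma_t}W(\nabla u_H)$ for a.e.\ such $t$. Dividing by $t$ and integrating gives $\log(H^2/(2d))\le C$, i.e., $d\ge cH^2$. For large $H$ there is therefore a point with $x_1=d$ at which $\partial_2u_H=0$.

\emph{Step 2 (Blow-up at the tip).}
Translate this point to the origin and normalize $u_H(0)=0$. Then $u_H$ is a minimizer in $Q_{d/2}$, with $|\nabla u_H|\le L$ and $\partial_2u_H>0$ for $x_1>0$. Let $\delta$ be as in Proposition \ref{prop:tip}. There is $M\ge2/\delta$, independent of $H$, such that $E[u_H,Q_R]\le MR$ for $R=d/2$.

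If this inequality holds for some $R\in[M/\delta,d/2]$, it also holds for $\theta R$ with some $\theta\in[\delta,1/2]$. Indeed, we take $\theta=1/2$ if $E[u_H,Q_R]<R/\delta$, and use Proposition \ref{prop:tip} otherwise. Hence $E[u_H,Q_R]\le CR$ for $1\le R\le d/2$.

As $H\to\infty$, a subsequence converges in $C^2_{\rm loc}$ to an entire minimizer $u$ with
\[
\partial_2u(0)=0,\qquad\partial_2u\ge0\ \text{ in }\{x_1\ge0\},\qquad E[u,Q_R]\le CR\ \text{ for }R\ge1.
\]
The first two properties show that $u$ is not planar.

\emph{Step 3 (Properties of the limit).}
The lower bound on the energy follows from Theorem \ref{thm:flat}(iii) and $E[u,Q_1]>0$. By \eqref{poinc}, the optimal constants there satisfy $|c_{2R}-c_R|\le C\sqrt R$, whence $\int_{Q_R}|u-x_2|^2\le CR^3$. Applying \eqref{onesided} to $u-x_2$ and integrating in $x_1$, we get $\int_{Q_R}|\partial_2u-1|\le CR^{3/2}$, which is the area bound. If $\{\partial_2u<p\}$ were bounded for some $p>-1$, then \eqref{single} would hold with $h=-\infty$, and $u$ would be planar by Corollary \ref{cor:liou}(b).

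Finally, suppose that $\nabla u$ depends only on $x\cdot\xi$, with $|\xi|=1$. Since $u-x_2$ is sublinear, we have $u=x_2+g(x\cdot\xi)$. The energy bound gives $\int_\R W(A+g'\xi)<\infty$. Thus $A+g'\xi$ tends to a well at both ends, and by sublinearity this well is $A$. It follows that $g'\in L^2(\R)$ and $g(t)=o(|t|^{1/2})$. Then $u$ is planar by Theorem \ref{thm:flat}(i), a contradiction.
\end{proof}

\section{Gluing with controlled excess}\label{sec:glue}

This section contains the proof of Proposition \ref{prop:glue}. We interpolate linearly, cover the set where the two functions are in different phases by flat cells, and replace the interpolant there by tents with slopes close to $\pm1$.

\begin{proof}[Proof of Proposition \ref{prop:glue}]
\emph{Step 1 (Linear interpolation).}
We write $\nu(\Omega):=\int_\Omega\nu$. The definition of $\nu$ gives
\begin{equation}\label{z}
|\nabla'z|^2+|\nabla^2z|^2+\dist^2(\partial_nz,\{0,\pm2\})\le C\nu.
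\end{equation}
By interpolation on vertical segments, $\rho^{-2}\int_S|\partial_nz|^2\le C\nu(S)$. We may therefore add $\rho^{-2}|\partial_nz|^2$ to $\nu$. Let $\phi$ be a cut-off with values in $[0,1]$, equal to $0$ on $Q_{r+2\rho}$ and to $1$ outside $Q_{r+3\rho}$, with $|\nabla^j\phi|\le C\rho^{-j}$ and variation at most $2$ on each vertical line. Choose $\kappa$ such that $|z\nabla\phi|\le1/8$, and set
\[
y:=s^0+\phi z,\qquad M:=\{x\in\overline{Q_{r+3\rho}}\setminus Q_{r+2\rho}:|\partial_nz|>1\}.
\]
By \eqref{pert} and \eqref{z},
\begin{align}
|\nabla'y|^2+(|\partial_ny|-1)_+^2&\le C\nu,&|\nabla^2y|^2&\le C(\nu+\fe(s^0))&&\text{in }S,\label{y1}\\
\fd(y)&\le C\nu,&\fe(y)&\le C(\nu+\fe(s^0)+\fe(s^1))&&\text{in }S\setminus M.\label{y2}
\end{align}

\emph{Step 2 (Covering of $M$).}
Consider the cells
\[
\Pi_\ell(x):=\Pi'_\ell(x)\times(x_n-\ell,x_n+\ell),\qquad\Pi_\ell'(x):=x'+Q'_{\ell^{3/2}}.
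\]
They are the balls of the metric $\max\{|x'-\tilde x'|_\infty^{2/3},|x_n-\tilde x_n|\}$. Let $\ell_*$ be the largest power of $2$ with $(8\ell_*)^{3/2}\le\rho$. Then $\Pi_{8\ell_*}(x)\Subset S$ for $x\in M$. Call a cell \emph{heavy} if $\nu(\Pi_\ell)\ge\delta_0|\Pi'_\ell|$. We claim that, for small $\delta_0$, every $x\in M$ is the center of a heavy cell with $\ell\in\{1,2,4,\dots,\ell_*\}$.

Suppose not. Say that a column of $\Pi_\ell(x)$ has type $j\in\{0,\pm2\}$ if $|\partial_nz-j|\le1/4$ along it. By \eqref{z}, the columns without a type form a fraction at most $C\delta_0$. The restrictions of $z$ to two columns of different types have squared $L^2$-distance at least $c\ell^3$. By Poincaré's inequality on $\Pi_\ell'$, the mean of this squared distance over all pairs of columns is at most $C\delta_0\ell^3$. Hence one type occupies all but a fraction $C\delta_0$ of the cell. For small $\delta_0$, this type is the same for $\ell$ and $2\ell$.

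For $\ell=1$, \eqref{z} and the Lipschitz bound on $\partial_nz$ show that $|\partial_nz-j|\le1/4$ in the whole cell. Thus $j=\pm2$, as $x\in M$. Then $\Pi_{\ell_*}(x)$ has type $\pm2$ as well, and
\[
\nu(\Pi_{\ell_*})\ge\rho^{-2}\int_{\Pi_{\ell_*}}z^2\ge c\rho^{-2}\ell_*^3|\Pi'_{\ell_*}|\ge c|\Pi'_{\ell_*}|.
\]
This is a contradiction for small $\delta_0$, and the claim follows.

For each $x\in M$ take the largest such heavy cell. A greedy selection by decreasing size gives finitely many disjoint cells $\Pi_{\ell_i}(x_i)$ among these, with $M\subset\bigcup_i\Pi_{2\ell_i}(x_i)$. We have
\begin{equation}\label{cells}
\sum_i|\Pi'_{\ell_i}|+\sum_i\int_{\Pi_{8\ell_i}(x_i)}\big(\nu+\fe(s^0)+\fe(s^1)\big)\le C\nu(S).
\end{equation}
Indeed, the first sum is controlled by heaviness. If $8\ell_i\le\ell_*$, then $\nu(\Pi_{8\ell_i}(x_i))\le C|\Pi'_{\ell_i}|$ by maximality. The remaining cells have comparable sizes, so their dilates have bounded overlap. The terms in $\fe$ are then estimated by \eqref{de}.

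\emph{Step 3 (Insertion of tents).}
For $t_0\in[0,\ell_*)$, let $\mathcal J_i$ be the family of intervals of the grid $t_0+\ell_i\mathbb Z$ which meet the vertical range of $\Pi_{2\ell_i}(x_i)$. It has at most five members. Averaging over $t_0$ and using \eqref{y1} and \eqref{cells}, we can choose $t_0$ such that
\begin{equation}\label{traces}
\sum_i\sum_{J\in\mathcal J_i}\sum_{t\in\partial J}\ell_i\int_{\Pi'_{4\ell_i}(x_i)}|\nabla'y(x',t)|^2\,dx'\le C\nu(S).
\end{equation}
For $J=[a,b]\in\mathcal J_i$ we define, on $\Pi'_{4\ell_i}(x_i)\times J$,
\[
T(x',t):=\min\big\{y(x',a)+k(t-a),\ y(x',b)+k(b-t)\big\},
\]
where $k=k(x'):=\max\{1,|y(x',b)-y(x',a)|/\ell_i\}$. Then $T=y$ for $t\in\partial J$, and
\begin{equation}\label{tent}
|\nabla'T|\le C\sum_{t\in\partial J}|\nabla'y(x',t)|,\qquad\int_J(|\partial_nT|-1)^2\,dt\le\int_J(|\partial_ny|-1)_+^2\,dt.
\end{equation}
Let $L':=\max\{1,\|\partial_ny\|_\infty\}$. Choose $\psi_i(x')\ge0$ which vanishes on $\Pi'_{2\ell_i}(x_i)$, equals $2L'\ell_i$ on $\partial\Pi'_{4\ell_i}(x_i)$, and satisfies $|\nabla'\psi_i|\le C\ell_i^{-1/2}$.

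Starting from $f=y$, we go through the pairs $(i,J)$ in order of increasing $\ell_i$, and replace $f$ by
\[
\med(f,\ T-\psi_i,\ T+\psi_i)\qquad\text{on }\Pi'_{4\ell_i}(x_i)\times J.
\]
The grids are nested, so earlier replacements have not changed $f$ on the hyperplanes $\{x_n\in\partial J\}$. Thus $f=T$ there. Since $|\partial_nf|,|\partial_nT|\le L'$, we have $|f-T|\le2L'\ell_i$. Each replacement therefore leaves $f$ unchanged on the boundary of its box, and preserves continuity and the bound $|\partial_nf|\le L'$.

Let $\hat y$ be the final function. At every point it equals $y$ or one of the functions $T\pm\psi_i$. At every point of $M$ it equals one of the latter. In particular, $|\nabla\hat y|\le C$. Put $\Sigma^*:=\bigcup_i\Pi_{8\ell_i}(x_i)$. Each box contributes at most $C|\Pi'_{\ell_i}|$ through $|\nabla'\psi_i|^2$. Hence \eqref{y1}--\eqref{tent} give
\begin{equation}\label{yhat}
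\int_{\Sigma^*}|\nabla'\hat y|^2+(|\partial_n\hat y|-1)^2\le C\nu(S).
\end{equation}

\emph{Step 4 (Number of phase changes).}
Call a Lipschitz function \emph{rising} on an interval if $f'\ge-1/2$ a.e., and \emph{falling} if $f'\le1/2$ a.e. Let $I$ be a component of the intersection of $\Sigma^*$ with a vertical line. Let $N(f)$ be the least number of rising or falling pieces into which $I$ can be divided, and let $N_I\ge1$ be the number of cells $\Pi_{8\ell_i}(x_i)$ meeting $I$. We claim that
\begin{equation}\label{count}
N(\hat y)\le C\Big(N_I+\int_I\nu\Big).
\end{equation}
Let $\Psi$ be Lipschitz and constant near $\pm1$, with $|\Psi(p)-p|\le1/8$. The function $g:=(1-\phi)\Psi(\partial_ns^0)+\phi\Psi(\partial_ns^1)$ satisfies $|g-\partial_ny|\le1/4$. Since $|\Psi'(p)|\le C||p|-1|$, \eqref{de} bounds its variation on $I$ by $C(1+\int_I\nu)$. On any interval where $g$ varies by at most $1/2$, the function $y$ is rising or falling. Thus $N(y)\le C(1+\int_I\nu)$.

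Next, let $l$ be affine with $l'\ge1$, and divide an interval into alternately rising and falling pieces for $f$. On a rising piece, $\max\{f,l\}$ is rising. On a falling piece, $f-l$ is strictly decreasing, so $\max\{f,l\}$ equals first $f$ and then $l$. The second part can be joined to the following rising piece. The number of pieces therefore grows by at most one. The same holds for the minimum and for $l'\le-1$. After splitting at the endpoints of $J$ and at the apex of $T$, we see that each replacement in Step 3 increases $N$ by at most $7$. This proves \eqref{count}.

Let $\mathcal N$ be the set of points $x$ such that $\{x'\}\times(x_n-1,x_n+1)$ lies in $\Sigma^*$ and $\hat y$ is neither rising nor falling on it. Each such segment contains a division point. Integrating \eqref{count} and using \eqref{cells}, we obtain $|\mathcal N|\le C\nu(S)$.

\emph{Step 5 (Mollification).}
We set
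\[
\tilde s:=y+(\hat y-y)*\varrho=\hat y*\varrho+(y-y*\varrho),
\]
the second expression being used only in $\Sigma:=\bigcup_i\Pi_{6\ell_i}(x_i)$. Outside $\Sigma$ we have $\tilde s=y$, so the boundary conditions hold, and $\fd(\tilde s)\le C\nu$ there by \eqref{y2}. For $x\in\Sigma$ we have $x+Q_1\subset\Sigma^*$, and
\[
\fe(\hat y*\varrho)(x)\le C\inf_{c,\pm}\int_{x+Q_1}|\hat y(\xi)\mp\xi_n-c|^2\,d\xi.
\]
On a rising column $|\partial_n\hat y-1|\le3||\partial_n\hat y|-1|$, and on a falling column the same bound holds for $|\partial_n\hat y+1|$. On the other columns we use $|\partial_n\hat y|\le L'$. Poincaré's inequality, applied first horizontally and then in each column, gives
\[
\fe(\hat y*\varrho)(x)\le C\int_{x+Q_1}|\nabla'\hat y|^2+(|\partial_n\hat y|-1)^2\,d\xi+C\int_{x'+Q'_1}\chi_{\mathcal N}(\xi',x_n)\,d\xi'.
\]
By \eqref{yhat} and Step 4, $\int_\Sigma\fe(\hat y*\varrho)\le C\nu(S)$. Finally, \eqref{y1} and \eqref{cells} yield
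\[
\int_\Sigma|\nabla(y-y*\varrho)|^2+|\nabla^2(y-y*\varrho)|^2\le C\int_{\Sigma^*}|\nabla^2y|^2\le C\nu(S).
\]
In view of \eqref{de} and \eqref{pert}, we conclude that $\int_\Sigma\fd(\tilde s)\le C\nu(S)$.
\end{proof}

\end{document}
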